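\documentclass[12pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Rem}{Rem}

\begin{document}

\title{Double ergodic averages along tempered F\o lner sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that double ergodic averages for two commuting actions of a countable abelian group converge almost everywhere along every tempered F\o lner sequence. This extends Bourgain's double recurrence theorem to all such sequences in the integers. It also shows that the cone condition of Bellow, Jones and Rosenblatt characterizes the moving intervals along which double averages converge.
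\end{abstract}

\maketitle

\section{Introduction}

We study the double ergodic averages
\begin{equation}\label{e:avg}
 A_n(f,g)(x)=\frac1{|F_n|}\sum_{t\in F_n}f(S^tx)\,g(T^tx)
\end{equation}
over sets $F_n$ of no prescribed shape or position. Our main result is that they converge almost everywhere under the hypothesis of Lindenstrauss's theorem for single averages. We apply it to double recurrence and to moving averages.

\subsection{A bilinear Lindenstrauss theorem}
Let $G$ be a countable abelian group. A \emph{system} is a probability space $(X,\mu)$ with two commuting measure-preserving actions $(S^t)_{t\in G}$ and $(T^t)_{t\in G}$. Finite nonempty sets $F_n\subset G$ form a F\o lner sequence if $|F_n\triangle(F_n+t)|/|F_n|\to0$ for each $t\in G$. The sequence is \emph{tempered} if, for some $K$ and all $n$,
\begin{equation}\label{e:temp}
 \Big|\bigcup_{k<n}(F_n-F_k)\Big|\le K|F_n|.
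\end{equation}
Every F\o lner sequence has a tempered subsequence. Lindenstrauss \cite{Lin} proved that along a tempered F\o lner sequence, the averages of $f(S^tx)$ converge almost everywhere for all $f\in L^1$. The limit is the conditional expectation of $f$ on the invariant sets.

\begin{theorem}\label{t:main}
Let $(F_n)$ be a tempered F\o lner sequence in a countable abelian group, and let $1\le p,q\le\infty$ with $1/p+1/q\le1$. Then for every system and all $f\in L^p(\mu)$, $g\in L^q(\mu)$, the averages \eqref{e:avg} converge almost everywhere.
\end{theorem}

Convergence in norm goes back to Conze and Lesigne \cite{CL}, and for general amenable groups to Bergelson, McCutcheon and Zhang \cite{BMZ}. Pointwise results have mostly concerned $G=\Z$ and $F_n=\{1,\dots,n\}$. There Bourgain \cite{Bou} treated two powers of one transformation. The case of two commuting transformations is a well-known question \cite{Fra}. Donoso and Sun \cite{DS} answered it for distal systems, and Durcik, Kova\v c, \v Skreb and Thiele \cite{DKST} proved norm-variation estimates.

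The work closest to ours in method is the recent proof by OpenAI \cite{O1,O2} of $L^3$ bounds for the triangular Hilbert transform, which is the singular integral counterpart of that question. See also \cite{THT} for further exponents. From \cite{O1,O2} we take the matrix energy $\tr\Sigma^{3/2}$, its Hessian estimates, the mixed trace inequality, and the device of switching and rescaling the dual function. The estimates in \cite{O1,O2} are for odd kernels on the line and their dyadic model. Theorem \ref{t:main} includes the intervals $\{1,\dots,n\}$, but its point is that no geometric assumption beyond \eqref{e:temp} is needed.

A tempered sequence may alternate many times between sets of comparable size, so even its linear averages obey no variation inequality depending only on $K$. We therefore bound $|A_n(f,g)|^2$ by an average of a nonnegative function, and dominate that average by a random walk for which a variation inequality does hold. Domination by Markov operators is familiar in the linear theory, see \cite{Bru,HLW}. The new difficulty is that $F_n$ may stop growing in some directions for a long time, while a random walk keeps spreading. We show that only boundedly many such directions exist at any time, and we correct the steps of the walk to remove them. The walk has heavy tails, which lets us write its increments in terms of differences of order at least three, as the trace inequality requires.

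Section \ref{s:outline} contains the main steps of the proof and Section \ref{s:proofs} the details. We make no claim for nonabelian groups.

\subsection{Double recurrence}
Taking for the two actions two powers of one transformation gives the following.

\begin{corollary}\label{c:dr}
Let $T$ be an invertible measure-preserving transformation of a probability space, let $a,b\in\Z$, and let $f,g,p,q$ be as in Theorem \ref{t:main}. For every tempered F\o lner sequence $(F_n)$ in $\Z$, the averages
\[
 \frac1{|F_n|}\sum_{t\in F_n}f(T^{at}x)\,g(T^{bt}x)
\]
converge almost everywhere.
\end{corollary}

Bourgain's theorem \cite{Bou} is the case of initial intervals. Recent extensions of it, such as \cite{FK}, keep these intervals and insert arithmetic weights. In Corollary \ref{c:dr} the sets may instead be far from the origin and have very small density in their convex hulls.

\subsection{Moving averages}
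Let $F_n=\{b_n,\dots,b_n+l_n-1\}$ with $b_n\in\Z$ and $l_n\to\infty$. These intervals satisfy the \emph{cone condition} if there is $C$ such that for all $s\ge1$
\begin{equation}\label{e:cone}
 |\{z\in\Z:\ |z-b_n|\le s-l_n\text{ for some }n\}|\le Cs.
\end{equation}
Bellow, Jones and Rosenblatt \cite{BJR} showed that this condition decides pointwise convergence of the linear moving averages; see also \cite{AR}. The same is true for double averages.

\begin{theorem}\label{t:moving}
For intervals $F_n$ as above, the averages \eqref{e:avg} converge almost everywhere for all pairs of commuting invertible measure-preserving transformations and all bounded $f,g$ if and only if \eqref{e:cone} holds. In that case they converge for all $f,g$ as in Theorem \ref{t:main}.
\end{theorem}

For example, Theorem \ref{t:moving} gives convergence when $b_n=2^{2^n}$ and $l_n=\sqrt{b_n}$.

\subsection{Notation}
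Constants $C,c>0$ depend at most on $K$, unless further parameters are displayed. We write $\E_{t\in F}$ for the average over a finite set and $\mathcal I_S$ for the $\sigma$-algebra of $S$-invariant sets. A character is a homomorphism $\theta:G\to\R/\Z$. We put $e(u)=e^{2\pi iu}$, write $\|u\|$ for the distance to the nearest integer, and set $\|\theta\|_D=\max_{a\in D}\|\theta(a)\|$. For a probability measure $\kappa$ on the acting group,
\[
 A(\kappa;f,g)(x)=\sum_t\kappa(t)f(S^tx)g(T^tx).
\]
Markov kernels act on measures from the right and on functions from the left.

\section{Outline of the proof of the main theorem}\label{s:outline}

Here we introduce the random walks, state what we need about them, and derive Theorem \ref{t:main}. Propositions \ref{p:var} and \ref{p:dom} and Lemmas \ref{l:spec} and \ref{l:select} are proved in Section \ref{s:proofs}.

\subsection{Chains}
Our corrections to the steps of the walk will have real coefficients, so we allow the walk to leave the group and be rounded back.

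Let $L$ be a free abelian group of countable rank and $V=L\otimes\R$. We consider groups $\Gamma=L+V'$, where $V'\subset V$ is the real span of finitely many elements of $L$. Thus $\Gamma/L$ is a torus. Call a nonzero $v\in\Gamma$ \emph{primitive} if $\R v\cap\Gamma=\Z v$. Then $\Gamma'=\Gamma+\R v$ is a group of the same kind. Each $p\in\Gamma'$ has a unique representation
\[
 p=[p]_v+uv,\qquad [p]_v\in\Gamma,\quad -1/2\le u<1/2.
\]

For $d\in\Gamma$, let $\mathsf B_d$ be the Markov kernel on $\Gamma$ that sends $p$ to $p+(\xi_0+\xi_1+\xi_2)d$, where the $\xi_i$ are independent and uniform on $\{-1,0,1\}$. Put
\[
 \mathsf J_d=\sum_{j\ge0}2\cdot3^{-j-1}\,\mathsf B_{2^jd}.
\]
Let $b$ be the convolution of three copies of $\mathbf 1_{[-1/2,1/2]}$. Its integer translates sum to one, and
\begin{equation}\label{e:spline}
 b(0)=\tfrac34,\quad b(\pm\tfrac12)=\tfrac12,\quad b(\pm1)=\tfrac18,\quad b(u)=0\text{ for }|u|\ge\tfrac32.
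\end{equation}
For primitive $v$, let $\mathsf R_v$ be the kernel from $\Gamma'$ to $\Gamma$ that sends $p$ to $p+uv$ with probability $b(u)$, for each $u$ with $p+uv\in\Gamma$. Put $\mathsf O_v=\mathsf J_{v/2}\mathsf R_v\mathsf B_v$.

There are two kinds of \emph{move} on $\Gamma$. A \emph{jump} is a finite convex combination of kernels $\mathsf J_d$ with $d\in\Gamma$, and leaves the group unchanged. An \emph{opening} is a kernel $\mathsf O_v$, and replaces $\Gamma$ by $\Gamma'$. A \emph{chain} is a finite sequence of moves $\mathsf M_1,\dots,\mathsf M_N$, starting on $L$. Its \emph{laws} are the probability measures on $L$ given by
\[
 \kappa_m=\delta_0\mathsf M_m\mathsf M_{m-1}\cdots\mathsf M_1,\qquad 0\le m\le N.
\]
We record three properties.
\begin{itemize}
\item[(M1)] Each move commutes with translations by elements of its target group.
\item[(M2)] The displacement under $\mathsf J_d$ or $\mathsf O_d$ is a multiple $ud$, and $\E|u|\le C$ for every starting point.
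\item[(M3)] For an absolute $c_0>0$ and all $|u|\le1$,
\[
 \mathsf J_d(p,\{p\})\ge c_0,\quad \mathsf J_d(p,\{p+d\})\ge c_0,\quad \mathsf O_v(p+uv,\{[p]_v\})\ge c_0.
\]
\end{itemize}
For the last inequality, let $\mathsf J_{v/2}$ stay put and let $\mathsf R_v$ choose a nearest point. This point is $[p]_v+kv$ with $|k|\le2$, and $\mathsf B_v$ can return it to $[p]_v$.

\subsection{A variation estimate}
The constant in the next estimate does not depend on the chain.

\begin{proposition}\label{p:var}
Let $\kappa_0,\dots,\kappa_N$ be the laws of a chain on $L$. For every system of $L$-actions, all real $f,g$ bounded by $1$, and all $J\ge1$,
\[
 \int\max_{m_0\le\dots\le m_J}\sum_{j=1}^J|A(\kappa_{m_j};f,g)-A(\kappa_{m_{j-1}};f,g)|\,d\mu\le C\sqrt J.
\]
\end{proposition}

\subsection{Characters of a tempered sequence}
Fix a sequence satisfying \eqref{e:temp} and $r\in\{1,\dots,6\}$. We work with the subsequence $F'_n=F_{6n+r}$, $n\ge1$.

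\begin{lemma}\label{l:spec}
There are nonempty finite sets $D_0\subset D_1\subset\cdots$ in $G$, probability measures $\nu_n$ on $D_n$, and an integer $R=R(K)$ such that the following hold for $n\ge1$.
\begin{itemize}
\item[(a)] $\nu_n(t)\ge c/|F'_n|$ for $t\in F'_n$.
\item[(b)] Among any $R$ characters with $\|\theta\|_{D_n}\le1/10$, there are two with $\|\theta-\theta'\|_{D_{n-1}}\le1/20$.
\item[(c)] For all $\delta,\varepsilon>0$ there is a set $\Theta_n$ of at most $C(\delta,\varepsilon)$ characters with the following property. If $\|\theta(y)\|\le\delta$ for all $\theta\in\Theta_n$ and for all $\theta$ with $\|\theta\|_{D_{n-1}}\le\varepsilon$, then
\[
 \|\nu_n(\cdot-y)-\nu_n\|_{\ell^1}\le C\delta.
\]
\end{itemize}
\end{lemma}

We turn this into linear algebra. Let $L$ have basis $e_a$, $a\in G$, and $e'_n$, $n\ge1$. Define $\pi:L\to G$ by $\pi(e_a)=a$ and $\pi(e'_n)=0$. Let $V_n\subset V$ be spanned by the $e_a$ with $a\in D_n$ and by all $e'_k$.

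For a character $\theta$, define a linear functional $\ell_\theta$ on $V$ by letting $\ell_\theta(e_a)$ be the representative of $\theta(a)$ in $[-1/2,1/2)$, and $\ell_\theta(e'_n)=0$. Then $\ell_\theta=\theta\circ\pi$ modulo $1$ on $L$. Set
\[
 \Xi_n=\{\theta:\|\theta\|_{D_n}\le1/10\},\qquad |v|_n=\sup_{\theta\in\Xi_n}|\ell_\theta(v)|.
\]
The seminorms $|\cdot|_n$ decrease with $n$. If $k$ is a positive integer and $\|\theta\|_{D_n}\le1/(10k)$, then $k\theta\in\Xi_n$ and $\ell_{k\theta}=k\ell_\theta$ on $V_n$. Hence
\begin{equation}\label{e:hom}
 |\ell_\theta(v)|\le|v|_n/k,\qquad v\in V_n.
\end{equation}
For $\theta,\theta'\in\Xi_n$ we have $\ell_\theta-\ell_{\theta'}=\ell_{\theta-\theta'}$ on $V_n$. So by (b), any $R$ elements of $\Xi_n$ include two with
\begin{equation}\label{e:close}
 |\ell_\theta(v)-\ell_{\theta'}(v)|\le\tfrac12|v|_{n-1},\qquad v\in V_{n-1}.
\end{equation}

\subsection{The selection algorithm}
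We would like to use $e_a$, with $a$ distributed according to $\nu_n$, as the $n$-th step of a walk. The sizes of these steps in a later seminorm $|\cdot|_m$ need not be summable. The next lemma corrects them by boundedly many vectors $v_k$ so that they are.

\begin{lemma}\label{l:select}
For each $N$ there are a set $\mathcal P\subset\{1,\dots,N\}$, vectors $v_n\in V_{n-1}$ for $n\in\mathcal P$, and vectors $w_{n,a}\in V_n$ for $1\le n\le N$, $a\in D_n$, with the following properties. Write $\Gamma_n=L+\sum_{k\in\mathcal P,\,k\le n}\R v_k$.
\begin{itemize}
\item[(i)] For $n\in\mathcal P$, the vector $v_n$ is a primitive element of $\Gamma_{n-1}$, and $|v_n|_{n-1}\le C$.
\item[(ii)] For each $n$ there is $\mathcal P_n\subset\mathcal P\cap[1,n]$ with $|\mathcal P_n|<R$ such that every $e_a-w_{n,a}$ is a linear combination of the $v_k$, $k\in\mathcal P_n$, with coefficients in $[-1,1]$.
\item[(iii)] For all $m\le N$,
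\[
 \sum_{n\le m}\max_a|w_{n,a}|_m+\sum_{n\in\mathcal P,\,n\le m}|v_n|_m\le C.
\]
\end{itemize}
\end{lemma}

\subsection{Domination}
The two lemmas lead to the following comparison.

\begin{proposition}\label{p:dom}
For all $\delta>0$ and $N\ge1$ there are a chain on a group $\widetilde L$, a homomorphism $\widetilde L\to G$, and times $m_1<\dots<m_N$ with the following property. The images $\tau_n$ in $G$ of the laws $\kappa_{m_n}$ satisfy
\[
 \E_{t\in F'_n}\varphi(t)\le C(\delta)\sum_t\tau_n(t)\varphi(t)+\delta
\]
for all $n\le N$ and all $\varphi:G\to[0,1]$.
\end{proposition}

\subsection{Completing the proof}
We first combine the two propositions.

\begin{lemma}\label{l:positive}
For each $\eta>0$ there is $\varepsilon=\varepsilon(K,\eta)>0$ with the following property. Let $\Phi:X\times X\to[0,1]$ be a finite sum of tensor products of bounded real functions. If $\int\Phi(S^tx,T^tx)\,d\mu\le\varepsilon$ for every $t\in G$, then
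\[
 \int\limsup_n\E_{t\in F_n}\Phi(S^tx,T^tx)\,d\mu\le\eta.
\]
\end{lemma}

\begin{proof}
Fix $r$ and $\delta$, and let $a_n(x)=\E_{t\in F'_n}\Phi(S^tx,T^tx)$. Given $J$, monotone convergence provides $1\le N_0<\dots<N_J$ such that
\[
 \int\limsup_na_n\,d\mu\le\delta+\int\max_{N_{j-1}<n\le N_j}a_n\,d\mu,\qquad 1\le j\le J.
\]
Apply Proposition \ref{p:dom} with $N=N_J$, and put $a'_n(x)=\sum_t\tau_n(t)\Phi(S^tx,T^tx)$. Each $a'_n$ has integral at most $\varepsilon$. Averaging over $j$ gives
\[
 \int\limsup_na_n\,d\mu\le2\delta+C(\delta)\varepsilon+\frac{C(\delta)}J\int\sum_{j=1}^J\max_{N_{j-1}<n\le N_j}|a'_n-a'_{N_{j-1}}|\,d\mu.
\]
We apply Proposition \ref{p:var} with $2J$ increments to each tensor product in $\Phi$, letting $\widetilde L$ act through $G$. The last integral is then at most $C(\Phi)\sqrt J$. Let $J\to\infty$, sum over the six values of $r$, and choose first $\delta$ and then $\varepsilon$.
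\end{proof}

The rest of the argument follows the extension method of Austin \cite{Aus} and Host \cite{Host}, which was adapted to group actions in \cite{CZ}.

\begin{proof}[Proof of Theorem \ref{t:main}]
We may assume that $1/p+1/q=1$ and that $f,g$ are real. H\"older's inequality and Lindenstrauss's theorem give
\begin{equation}\label{e:holder}
 \int\limsup_n|A_n(f,g)|\,d\mu\le\|f\|_p\|g\|_q.
\end{equation}
By density it therefore suffices to treat $|f|\le1/2$ and $|g|\le1$. Passing to the factor generated by $f$ and $g$, we assume that $X$ is a standard Borel space. Write $\osc(f,g)$ for the difference between the upper and lower limits of $A_n(f,g)$. Fix $\eta>0$ and take $\varepsilon$ from Lemma \ref{l:positive}.

\textbf{Functions of small box norm.} Put $Q^t=S^tT^{-t}$. Let $\mu_1$ be the relatively independent square of $\mu$ over $\mathcal I_Q$, and let $\mu_2$ be the relatively independent square of $\mu_1$ over $\mathcal I_{S\times S}$. Set
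\[
 [\phi]=\int\phi^{\otimes4}\,d\mu_2=\|\E(\phi\otimes\phi\mid\mathcal I_{S\times S})\|_{L^2(\mu_1)}^2.
\]
We claim that, in any standard system and for real $|\phi|\le1$,
\begin{equation}\label{e:box}
 [\phi]<\varepsilon^2\quad\Longrightarrow\quad\int\limsup_n|A_n(\phi,g)|^2\,d\mu\le\eta.
\end{equation}
Define
\[
 \Phi(x,x')=\E_{s\in F_l}\big(\E_{a\in F_k}\phi(S^{a+s}x)g(T^{a+s}x')\big)^2.
\]
By the F\o lner property and Jensen's inequality, the upper limit in \eqref{e:box} is at most the one in Lemma \ref{l:positive}. Let $\phi_{a,a'}=(\phi\circ S^a)(\phi\circ S^{a'})$. Expanding the square and substituting $x\mapsto T^{-t-s}x$ gives, for every $t$,
\[
 \int\Phi(S^tx,T^tx)\,d\mu\le\E_{a,a'\in F_k}\|\E_{s\in F_l}\phi_{a,a'}\circ Q^s\|_2.
\]
As $l\to\infty$, the right side tends to the average of $\|\E(\phi_{a,a'}\mid\mathcal I_Q)\|_2$. The average of the squares of these norms is
\[
 \|\E_{a\in F_k}(\phi\otimes\phi)\circ(S\times S)^a\|_{L^2(\mu_1)}^2,
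\]
which tends to $[\phi]$ as $k\to\infty$. So the hypothesis of Lemma \ref{l:positive} holds for suitable $k,l$, and \eqref{e:box} follows.

\textbf{Passing to an extension.} Let $\mathcal Z=\mathcal I_S\vee\mathcal I_Q$. Lifting $f,g$ to an extension does not change $\int\osc(f,g)\,d\mu$. We replace $X$ by a standard extension in which $\|\E(f\mid\mathcal Z)\|_2^2$ is less than $\varepsilon^4$ below its supremum over all standard extensions. Write $f=f'+\phi$ with $f'=\E(f\mid\mathcal Z)$.

The measure $\mu_2$ is invariant under the commuting actions
\[
 S_*=S\times S\times\mathrm{id}\times\mathrm{id},\qquad Q_*=Q\times\mathrm{id}\times Q\times\mathrm{id}.
\]
With $T_*=S_*Q_*^{-1}$, this defines a further extension through the first coordinate. Its $\sigma$-algebra $\mathcal Z_*$ contains the lift of $\mathcal Z$. The function $\phi(x_2)$ is $Q_*$-invariant and $\phi(x_3)\phi(x_4)$ is $S_*$-invariant. Hence, by near maximality,
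\[
 [\phi]^2\le\|\E(\phi\mid\mathcal Z_*)\|_2^2=\|\E(f\mid\mathcal Z_*)\|_2^2-\|f'\|_2^2<\varepsilon^4.
\]
Thus \eqref{e:box} gives $\int\osc(\phi,g)\,d\mu\le2\sqrt\eta$.

If $u$ is $S$-invariant and $v$ is $Q$-invariant, both bounded, then
\[
 A_n(uv,g)(x)=u(x)\,\E_{t\in F_n}(vg)(T^tx),
\]
which converges almost everywhere. Sums of such products approximate $f'$ in $L^1$, so $\osc(f',g)=0$ by \eqref{e:holder}. Therefore $\int\osc(f,g)\,d\mu\le2\sqrt\eta$, and $\eta$ was arbitrary.
\end{proof}

\section{Proofs of the auxiliary results}\label{s:proofs}

\subsection{Characters of a tempered sequence}
The compactness statement in the following proof is a form of the almost-periodicity of convolutions, compare \cite{CS}.

\begin{proof}[Proof of Lemma \ref{l:spec}]
We use the indices of the original sequence. Let $U_n=\{0\}\cup\bigcup_{k\le n}(F_k\cup-F_k)$, and write $jU$ for the $j$-fold sumset. We first show that
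\begin{equation}\label{e:sumset}
 |F_n+2U_{n-2}|\le K_1|F_n|,\qquad K_1=(K+1)^5,\quad n\ge3.
\end{equation}
Put $W=\{0\}\cup\bigcup_{k\le n-2}F_k$, so that $|F_{n-1}-W|\le(K+1)|F_{n-1}|$. By Petridis's lemma \cite{Pet}, some nonempty $Y\subset F_{n-1}$ satisfies $|Y-W+Z|\le(K+1)|Y+Z|$ for all finite $Z$. Ruzsa's triangle inequality now gives
\[
 |F_n+2W-2W|\,|Y|\le|F_n+2W-Y|\,|Y-2W|\le(K+1)^4|F_n-Y|\,|Y|.
\]
Since $|F_n-Y|\le K|F_n|$ and $U_{n-2}\subset W-W$, this proves \eqref{e:sumset}.

Write $\widehat F(\theta)=\E_{a\in F}e(\theta(a))$. We claim the following for $n\ge5$.
\begin{itemize}
\item[($*$)] Among any $C(\delta,\varepsilon)$ characters with $|\widehat{F_n}(\theta)|\ge\delta$, there are two with $\|\theta-\theta'\|_{3U_{n-4}}\le\varepsilon$.
\end{itemize}
Let $Y=F_{n-2}+U_{n-4}$. With normalized counting measures, consider
\[
 P:L^2(F_n+Y)\to L^2(Y),\qquad P\psi(y)=\E_{a\in F_n}\psi(a+y).
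\]
Its squared Hilbert--Schmidt norm is $|F_n+Y|/|F_n|\le K_1$. So the image of the unit ball lies within $\gamma$ of a ball of radius $\sqrt{K_1}$ in a space of dimension at most $K_1\gamma^{-2}$, for each $\gamma>0$. Its covering numbers are therefore bounded in terms of $K$ and the radius. Since $Pe(\theta)=\widehat{F_n}(\theta)e(\theta)$, among sufficiently many of our characters there are two for which $\psi=e(\theta-\theta')$ satisfies $\|\psi-1\|_{L^2(Y)}\le\varepsilon/(2\sqrt{K_1})$. Also $|Y|\le K_1|F_{n-2}|$ by \eqref{e:sumset}. For $u\in U_{n-4}$ it follows that
\[
 4\|(\theta-\theta')(u)\|\le|\psi(u)-1|=\|\psi(\cdot+u)-\psi\|_{L^2(F_{n-2})}\le\varepsilon.
\]
This proves ($*$).

Now set $D_j=3U_{6j+r}$. For $j\ge1$ and $n=6j+r$, let $\nu_j$ be the convolution of the uniform measures on $F_n+F_{n-2}$ and $-F_{n-2}$. It is supported in $D_j$, its support has at most $K_1|F_n|$ points, and it equals $|F_n+F_{n-2}|^{-1}$ on $F_n$. This gives (a). If $\|\theta\|_{D_j}\le1/10$ then $|\widehat{F_n}(\theta)|\ge1/2$, so (b) follows from ($*$).

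For (c), Cauchy--Schwarz and Plancherel give
\[
 \|\nu_j(\cdot-y)-\nu_j\|_{\ell^1}^2\le2K_1\sup_\theta|\widehat{F_{n-2}}(\theta)|^2|e(\theta(y))-1|^2.
\]
Among the characters with $|\widehat{F_{n-2}}(\theta)|\ge\delta$, choose a maximal set $\Theta_j$ whose distinct elements satisfy $\|\theta-\theta'\|_{D_{j-1}}>\varepsilon$. Its size is bounded by ($*$). Under the hypothesis on $y$, each character with $|\widehat{F_{n-2}}(\theta)|\ge\delta$ satisfies $\|\theta(y)\|\le2\delta$. The supremum is thus at most $C\delta^2$.
\end{proof}

\subsection{The selection algorithm}

\begin{proof}[Proof of Lemma \ref{l:select}]
We describe a recursive procedure. A call of depth $\rho$ receives an interval $I$ of indices and vectors $u_{n,a}\in V_n$, for $n\in I$ and $a\in D_n$, with $|u_{n,a}|_n\le3^\rho$. The first call has $\rho=0$, $I=\{1,\dots,N\}$ and $u_{n,a}=e_a$.

A call divides $I$ into blocks from left to right. Let $s$ be the first index of $I$ not yet in a block. Let $\mathcal W$ be the set of vectors output so far by this call and its subcalls. These have indices less than $s$ and lie in $V_{s-1}$. We look for $t\in I$ and $w\in\mathcal W$ with
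\begin{equation}\label{e:stat}
 t\ge s,\qquad |w|_t>\tfrac12|w|_{s-1}.
\end{equation}

\textbf{Case 1.} If there are none, the next block is $\{s\}$ and we output $w_{s,a}=u_{s,a}$ for $a\in D_s$.

\textbf{Case 2.} Otherwise choose a pair with $t$ as large as possible. The next block is $[s,t]$. Pick $\theta\in\Xi_t$ with $|\ell_\theta(w)|>\frac12|w|_{s-1}$, and let $k$ be the least positive integer with $k|w|_{s-1}\ge2\cdot3^\rho$. Put $s$ in $\mathcal P$ and output
\[
 v_s=kw+e'_s.
\]
Then make a call of depth $\rho+1$ on $[s,t]$ with the vectors
\begin{equation}\label{e:elim}
 u'_{n,a}=u_{n,a}-\frac{\ell_\theta(u_{n,a})}{\ell_\theta(v_s)}\,v_s.
\end{equation}
Here $|\ell_\theta(u_{n,a})|\le3^\rho$ and $|\ell_\theta(v_s)|>\frac12|v_s|_{s-1}\ge3^\rho$. So the coefficient lies in $[-1,1]$, and $|u'_{n,a}|_n\le3^{\rho+1}$ as required.

Each call starts with $\mathcal W$ empty, hence with Case 1. The procedure therefore terminates and defines each $v_s$ at most once.

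We next bound the depth. Every vector made during the subcall in Case 2 is a linear combination of the vectors \eqref{e:elim} and the $e'_j$, and is thus annihilated by $\ell_\theta$. Suppose that $n$ lies in nested Case 2 blocks $[s_1,t_1]\supset\dots\supset[s_\rho,t_\rho]$, with characters $\theta_1,\dots,\theta_\rho$. All these characters lie in $\Xi_n$, and $v_{s_j}\in V_{n-1}$. For $i<j$,
\[
 |\ell_{\theta_j}(v_{s_j})-\ell_{\theta_i}(v_{s_j})|=|\ell_{\theta_j}(v_{s_j})|>\tfrac12|v_{s_j}|_{s_j-1}\ge\tfrac12|v_{s_j}|_{n-1}.
\]
By \eqref{e:close}, $\rho<R$. This proves (ii), with $\mathcal P_n$ the set of left endpoints of all Case 2 blocks containing $n$.

By induction, each output with index $n$ lies in $\Gamma_n$ and has no $e'_j$-component for $j>n$. Hence $v_s\in\Gamma_{s-1}$. Its $e'_s$-coordinate is $1$, while that coordinate is an integer throughout $\Gamma_{s-1}$, so $v_s$ is primitive. The minimality of $k$ gives $|v_s|_{s-1}\le\max\{|w|_{s-1},4\cdot3^\rho\}$. Another induction then shows that $|v_s|_{s-1}$ and $|w_{n,a}|_n$ are at most $4\cdot3^R$. This proves (i).

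For (iii), we show that the sum over the outputs of a call of depth $\rho$ and its subcalls is at most $C_\rho$, for every $m\in I$. There are no calls of depth $R$, so we put $C_R=0$ and use downward induction. Let $I_1,I_2,\dots$ be the blocks of the call. For $m\in I_i$, the block $I_i$ contributes at most $C'=4\cdot3^R+C_{\rho+1}$. The same bound holds for later $m$ because the seminorms decrease.

If $w$ was output in one of $I_1,\dots,I_i$ and $I_{i+2}$ exists, then
\[
 |w|_{\min I_{i+2}}\le\tfrac12|w|_{\max I_i}.
\]
This follows from the failure of \eqref{e:stat} if $I_{i+1}$ is in Case 1, and from the maximality of $t$ if it is in Case 2. Thus $I_i$ contributes at most $2^{-\lfloor j/2\rfloor}C'$ when $m\in I_{i+j}$. Summing in $j$, we may take $C_\rho=4C'$.
\end{proof}

\subsection{Domination}

\begin{proof}[Proof of Proposition \ref{p:dom}]
Take the vectors from Lemma \ref{l:select}. For $n=1,\dots,N$, perform the opening $\mathsf O_{v_n}$ if $n\in\mathcal P$, and then the jump $\sum_a\nu_n(a)\mathsf J_{w_{n,a}}$. By (i) and (ii) this is a chain. Let $\sigma_n$ be its law after the $n$-th jump. Let $\mathsf K_n$ be the kernel from $\Gamma_n$ to $L$ composed of all earlier moves. By (M3),
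\begin{equation}\label{e:last}
 \sigma_n\ge c_0\,\delta_0\mathsf K_n,\qquad \sigma_n\ge c_0\sum_a\nu_n(a)\,\delta_{w_{n,a}}\mathsf K_n.
\end{equation}

Obtain $\mathsf K'_n$ from $\mathsf K_n$ by replacing $\mathsf O_{v_k}$ with the map $p\mapsto[p]_{v_k}$ for each $k\in\mathcal P_n$. Let $Y$ have law $\delta_0\mathsf K'_n$. We claim that
\begin{equation}\label{e:harnack}
 \delta_z\mathsf K_n\ge c_0^R\,\delta_0\mathsf K'_n\qquad\text{for }z=\sum_{k\in\mathcal P_n}u_kv_k,\quad|u_k|\le1.
\end{equation}
The moves are applied in decreasing order of time. Until the opening along $v_k$ is reached, $u_kv_k$ lies in the target group, and (M1) carries it along unchanged. At that opening, (M3) removes it at the cost of a factor $c_0$. This proves \eqref{e:harnack}.

Combining \eqref{e:last}, \eqref{e:harnack} and (ii), we see that $\sigma_n$ is at least $c$ times the law of $Y$. It is also at least $c$ times the law of $e_a+Y$, where $a$ has law $\nu_n$ and is independent of $Y$. Moreover, $Y$ is a sum of multiples of vectors $w_{k,a}$ with $k<n$ and $v_k$ with $k\le n$. By (M2), (i) and (iii),
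\[
 Y\in L\cap V_{n-1},\qquad \E|Y|_{n-1}\le C_1.
\]

Let $\widetilde L=L\times L$, and perform each move of our chain first in one factor and then in the other. This is a chain whose laws include $\sigma_n\otimes\sigma_n$. We map $\widetilde L$ to $G$ by $(z,z')\mapsto\pi(z-z')$. The resulting $\tau_n$ is at least $c$ times the law of $a+y$, where $y=\pi(Y-Y')$ and $Y'$ is an independent copy of $Y$.

Let $k=\lceil4C_1/\delta\rceil$, and take $\Theta_n$ from Lemma \ref{l:spec}(c) with $\varepsilon=1/(10k)$. The event $|Y|_{n-1}\le2C_1$ has probability at least $1/2$. Split it into $C(\delta)$ parts, on each of which every $\theta(\pi Y)$ with $\theta\in\Theta_n$ stays in an arc of length $\delta$. By Cauchy--Schwarz, $Y$ and $Y'$ fall in the same part with probability at least $c(\delta)>0$.

In that case $\|\theta(y)\|\le\delta$ for $\theta\in\Theta_n$. By \eqref{e:hom}, the same holds whenever $\|\theta\|_{D_{n-1}}\le\varepsilon$. Lemma \ref{l:spec}(c) now yields
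\[
 \sum_t\tau_n(t)\varphi(t)\ge c(\delta)\Big(\sum_t\nu_n(t)\varphi(t)-C\delta\Big).
\]
We conclude by Lemma \ref{l:spec}(a), after replacing $\delta$ by a small multiple of itself.
\end{proof}

\subsection{Matrix inequalities}
The estimates in this subsection are versions of those in \cite{O1,O2}. We include short proofs. All matrices are real, and all constants from here on are absolute.

For $\Sigma\ge0$ put $\Psi(\Sigma)=\tr\Sigma^{3/2}$. For symmetric $Z$ vanishing on $\ker\Sigma$, put
\[
 H_\Sigma(Z)=\sum_{k,l}\frac{Z_{kl}^2}{\sqrt{s_k}+\sqrt{s_l}},
\]
computed in an orthonormal eigenbasis for the positive eigenvalues $s_k$ of $\Sigma$. This is a positive quadratic form in $Z$. By the divided difference formula, $\frac32H_\Sigma$ is the Hessian of $\Psi$ on the range of $\Sigma$. In particular $\Psi$ is convex. We write
\[
 \Rem(\Sigma',\Sigma)=\Psi(\Sigma')-\Psi(\Sigma)-\tfrac32\tr\big(\Sigma^{1/2}(\Sigma'-\Sigma)\big).
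\]

\begin{lemma}\label{l:matrix}
\begin{itemize}
\item[(a)] If $0\le\Sigma\le\gamma\Sigma'$, then $H_{\Sigma'}(Z)\le\sqrt\gamma\,H_\Sigma(Z)$.
\item[(b)] If $0\le\Sigma'\le3\Sigma$, then $\Rem(\Sigma',\Sigma)$ lies between $cH_\Sigma(\Sigma'-\Sigma)$ and $CH_\Sigma(\Sigma'-\Sigma)$.
\item[(c)] Let $W_i$, $i\in\Z/3\Z$, have cyclically compatible sizes, and put $Y_i=[\,W_i\ \ W_{i-1}^*\,]$. For symmetric $E_i$ of operator norm at most $6$,
\[
 |\tr(E_0W_0E_1W_1E_2W_2)|\le C\sum_iH_{Y_i^*Y_i}(Y_i^*E_iY_i).
\]
\end{itemize}
\end{lemma}

\begin{proof}
Completing the square gives
\[
 H_\Sigma(Z)=\sup_{Z'=Z'^*}\big(2\tr(Z'Z)-2\tr(\Sigma^{1/2}Z'^2)\big).
\]
So (a) follows from operator monotonicity of the square root. For (b), put $Z=\Sigma'-\Sigma$. Taylor's formula gives
\[
 \Rem(\Sigma',\Sigma)=\tfrac32\int_0^1(1-t)H_{\Sigma+tZ}(Z)\,dt,
\]
and we apply (a) using $(1-t)\Sigma\le\Sigma+tZ\le3\Sigma$.

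For (c), take singular value decompositions $W_i=\sum_ks_{i,k}u_{i,k}v_{i,k}^*$ with $s_{i,k}>0$. Put $E_i(k,l)=\langle v_{i-1,k},E_iu_{i,l}\rangle$. We have $Y_i^*Y_i\le2\diag(W_i^*W_i,W_{i-1}W_{i-1}^*)$. Applying (a) and keeping only the off-diagonal block $W_{i-1}E_iW_i$ gives
\[
 q_i:=\sum_{k,l}\frac{s_{i-1,k}^2s_{i,l}^2}{s_{i-1,k}+s_{i,l}}E_i(k,l)^2\le\sqrt2\,H_{Y_i^*Y_i}(Y_i^*E_iY_i).
\]
The trace equals
\[
 \sum_{j,k,l}s_{0,j}s_{1,k}s_{2,l}\,E_0(l,j)E_1(j,k)E_2(k,l).
\]
Split the sum according to which of the three singular values is largest, breaking ties by the first index. Consider the part where $s_{0,j}$ is largest. For fixed $j$, the pair $(k,l)$ runs over a product set, and the matrix $(E_2(k,l))$ has norm at most $6$. This part is therefore at most
\[
 6\sum_js_{0,j}\Big(\sum_{s_{1,k}\le s_{0,j}}s_{1,k}^2E_1(j,k)^2\Big)^{1/2}\Big(\sum_{s_{2,l}\le s_{0,j}}s_{2,l}^2E_0(l,j)^2\Big)^{1/2}\le12\sqrt{q_0q_1}.
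\]
The other two parts are estimated in the same way.
\end{proof}

\subsection{Windows and energies}
We prepare the proof of Proposition \ref{p:var}. Fix a third real function $h$ with $|h|\le1$. For $x\in X$, define arrays on $L\times L$ by
\begin{gather*}
 f_0(y_0,y_1)=h(S^{-y_0}T^{-y_1}x),\qquad f_1(y_1,y_2)=f(S^{y_1+y_2}T^{-y_1}x),\\
 f_2(y_2,y_0)=g(S^{-y_0}T^{y_0+y_2}x).
\end{gather*}
Translating $(y_0,y_1,y_2)$ by a triple with sum zero has the same effect as applying a measure-preserving map to $x$.

Given finitely supported probability measures $\beta_0,\beta_1,\beta_2$ on $L$, set
\[
 W_i(y,y')=\beta_i(y)^{1/2}f_i(y,y')\beta_{i+1}(y')^{1/2},\qquad Y_i=[\,W_i\ \ W_{i-1}^*\,],
\]
and
\[
 \Lambda=\tr(W_0W_1W_2),\qquad P_i=\Psi(W_iW_i^*),\qquad M_i=\Psi(Y_iY_i^*).
\]
The form $\Lambda$ is trilinear in the $\beta_i$ and bounded by $1$. The energies $P_i$ and $M_i$ are bounded by $2^{3/2}$. They are convex in each $\beta_j$ separately. For $M_i$, this holds because $Y_iY_i^*$ is linear in $(\beta_{i+1},\beta_{i-1})$, while $Y_i^*Y_i$ is linear in $\beta_i$ and has the same nonzero eigenvalues. The argument for $P_i$ is the same.

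A \emph{window family} on $\Gamma$ is a measurable family $(\alpha_p)_{p\in\Gamma}$ of finitely supported probability measures on $L$, with $\alpha_{p+y}=\alpha_p(\cdot-y)$ for $y\in L$. For $\mathcal F$ equal to $\Lambda$, $P_i$ or $M_i$, and $s\in\Gamma$, define
\[
 \langle\mathcal F\rangle_\alpha(s)=\int_{(\Gamma/L)^2}\int_X\mathcal F(x;\alpha_{p_0},\alpha_{p_1},\alpha_{p_2})\,d\mu\,dp_0\,dp_1,\qquad p_2=s-p_0-p_1.
\]
The inner integral is $L$-periodic in $p_0$ and $p_1$, and the outer one uses Haar probability measure. Replacing each $\alpha_{p_i}$ by $\alpha_{p_i+d_i}$ replaces $s$ by $s+d_0+d_1+d_2$. In particular $\langle P_i\rangle_\alpha$ is constant in $s$, since $P_i$ involves only two of the windows. We abbreviate $\lambda_\alpha=\langle\Lambda\rangle_\alpha$.

We use two operations on window families. The first is smoothing along $d\in\Gamma$:
\[
 \alpha^d_p=\tfrac13(\alpha_{p-d}+\alpha_p+\alpha_{p+d}),\qquad \lambda_{\alpha^d}=\mathsf B_d\lambda_\alpha.
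\]
The second is extension to $\Gamma+\R v$ for primitive $v$, given by $\widetilde\alpha_p=\alpha_{[p]_v}$. It satisfies
\begin{equation}\label{e:ext}
 \langle\mathcal F\rangle_{\widetilde\alpha}=\mathsf R_v\langle\mathcal F\rangle_\alpha.
\end{equation}
To see this, write $p_i=q_i+u_iv$ with $q_i=[p_i]_v$. Then $q_0,q_1$ are Haar distributed modulo $L$, the variables $u_0,u_1$ are uniform, and all four are independent. For each $u$ with $s-uv\in\Gamma$, we have $u_0+u_1+u_2=u$ with probability $b(u)$. On that event $q_0+q_1+q_2=s-uv$, which gives \eqref{e:ext}.

Let $\Delta_d\lambda(s)=\lambda(s+d)-2\lambda(s)+\lambda(s-d)$. For a large absolute constant $C_0$, define the total energy
\[
 \mathcal E(\alpha)=\sum_i\langle M_i\rangle_\alpha(0)+C_0\sum_i\langle P_i\rangle_\alpha.
\]

\begin{lemma}\label{l:energy}
Put $\omega_d(s)=|\Delta_d^2\lambda_\alpha(s)|+|\Delta_d^3\lambda_\alpha(s)|$. For all $d\in\Gamma$ and all primitive $v$,
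\begin{align}
 \omega_d(0)&\le C\big(\mathcal E(\alpha)-\mathcal E(\alpha^d)\big),\label{e:en1}\\
 \omega_v(-v)+\omega_v(0)+\omega_v(v)&\le C\big(\mathcal E(\alpha)-\mathcal E(\widetilde{\alpha^v})\big).\label{e:en2}
\end{align}
\end{lemma}

\begin{proof}
Write $\phi_i=\langle M_i\rangle_\alpha$ and $\Pi=\sum_i(\langle P_i\rangle_\alpha-\langle P_i\rangle_{\alpha^d})$. Each summand of $\Pi$ is nonnegative by separate convexity.

\textbf{Second differences of the mixed energies.} We claim that
\begin{equation}\label{e:second}
 |\Delta_d\phi_i(s)|\le C\Pi\qquad\text{for all }s.
\end{equation}
Take $i=0$, the other cases being the same, and fix $\beta_0=\alpha_{p_0}$. For $\xi\in\{-1,0,1\}$, let $A_\xi=W_0W_0^*$ with $\beta_1=\alpha_{p_1+\xi d}$, and let $B_\xi=W_2^*W_2$ with $\beta_2=\alpha_{p_2+\xi d}$. Let $A$ and $B$ be their averages over $\xi$. Then $\Delta_d\phi_0(s)$ is the integral of
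\[
 \Psi(A_1+B_0)-\Psi(A_0+B_0)-\Psi(A_1+B_{-1})+\Psi(A_0+B_{-1}).
\]
Expand each term about $A+B$. The constant and linear parts cancel. By Lemma \ref{l:matrix}(a) and (b), the remainders are bounded by a constant times
\[
 \sum_\xi\big(H_A(A_\xi-A)+H_B(B_\xi-B)\big)\le C\big(\E_\xi\Psi(A_\xi)-\Psi(A)+\E_\xi\Psi(B_\xi)-\Psi(B)\big).
\]
The integral of $\E_\xi\Psi(A_\xi)$ is $\langle P_0\rangle_\alpha$. By convexity in $\beta_0$, the integral of $\Psi(A)$ is at least $\langle P_0\rangle_{\alpha^d}$. The same applies to $B$ and $P_2$, which proves \eqref{e:second}.

\textbf{Higher differences of the form.} Now form $W_i$ and $Y_i$ with the three windows $\alpha^d_{p_i}$. On the support of $\alpha^d_{p_i}$ define
\[
 \Sigma_{i,\xi}=Y_i^*\diag(\alpha_{p_i+\xi d}/\alpha^d_{p_i})Y_i,\qquad \Sigma_i=Y_i^*Y_i=\E_\xi\Sigma_{i,\xi},
\]
and let $\mathcal G_i=\E_\xi\Psi(\Sigma_{i,\xi})-\Psi(\Sigma_i)$. The number $\Psi(\Sigma_{i,\xi})$ is the value of $M_i$ when its $i$-th window is replaced by $\alpha_{p_i+\xi d}$. Convexity in the other two windows therefore gives
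\[
 \langle M_i\rangle_{\alpha^d}(s)+\langle\mathcal G_i\rangle(s)\le\mathsf B_d\phi_i(s),
\]
where $\langle\mathcal G_i\rangle$ denotes the same integral over $x,p_0,p_1$.

For each $i$, choose $(c_{i,\xi})_\xi$ among $(1,-2,1)$, $(0,-1,1)$ and $(-1,1,0)$. Put
\[
 E_i=\diag\Big(\sum_\xi c_{i,\xi}\alpha_{p_i+\xi d}/\alpha^d_{p_i}\Big).
\]
Then $\|E_i\|\le6$ and $Y_i^*E_iY_i=\sum_\xi c_{i,\xi}(\Sigma_{i,\xi}-\Sigma_i)$. By Lemma \ref{l:matrix}(b) and (c),
\[
 |\tr(E_0W_0E_1W_1E_2W_2)|\le C\sum_i\mathcal G_i.
\]
If we use each of the three choices once, the trace integrates to $\Delta_d^2\lambda_\alpha(s)$. If we use the first choice three times, it integrates to $\Delta_d^3\lambda_\alpha(s)$. Hence
\begin{equation}\label{e:offset}
 c\,\omega_d(s)+\sum_i\langle M_i\rangle_{\alpha^d}(s)\le\sum_i\mathsf B_d\phi_i(s).
\end{equation}

\textbf{Conclusion.} For \eqref{e:en1}, evaluate \eqref{e:offset} at $s=0$. For \eqref{e:en2}, take $d=v$ and average \eqref{e:offset} over $s=-v,0,v$ with weights $\frac18,\frac34,\frac18$. By \eqref{e:ext}, this produces the mixed energies of $\widetilde{\alpha^v}$ on the left. In both cases the right side is $\sum_i\E\,\phi_i(\zeta d)$ for a symmetric random integer $\zeta$ with $|\zeta|\le4$. Since
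\[
 \phi_i(kd)+\phi_i(-kd)-2\phi_i(0)=\sum_{|j|<k}(k-|j|)\Delta_d\phi_i(jd),\qquad k\ge1,
\]
it is at most $\sum_i\phi_i(0)+C\Pi$ by \eqref{e:second}. Extension does not change the $\langle P_i\rangle$. Taking $C_0\ge C$ gives both inequalities.
\end{proof}

\subsection{The variation estimate}
Each move corresponds to a random operation on window families. For $\mathsf J_d$ we smooth along $2^jd$, where $j$ is chosen with probability $2\cdot3^{-j-1}$. For a general jump we first choose $d$ at random. For $\mathsf O_v$ we pass to $\widetilde{\alpha^v}$ and then perform the operation for $\mathsf J_{v/2}$. If the move $\mathsf M$ takes $\alpha$ to $\alpha'$, then $\E\lambda_{\alpha'}=\mathsf M\lambda_\alpha$.

\begin{lemma}\label{l:move}
For every move,
\[
 \E|\lambda_{\alpha'}(0)-\lambda_\alpha(0)|\le C\,\E\big(\mathcal E(\alpha)-\mathcal E(\alpha')\big).
\]
\end{lemma}

\begin{proof}
Write $\lambda=\lambda_\alpha$. Consider first $\mathsf J_d$, and let $\epsilon_j=\mathcal E(\alpha)-\mathcal E(\alpha^{2^jd})$. Iterating the identity $\Delta_d=\frac14\Delta_{2d}-\frac14\Delta_d^2$, and using that $\lambda$ is bounded, we obtain from \eqref{e:en1}
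\[
 |\Delta_{2^id}\lambda(0)|\le\sum_{j\ge i}4^{i-j-1}|\Delta_{2^jd}^2\lambda(0)|\le C\sum_{j\ge i}4^{i-j}\epsilon_j.
\]
Since $\mathsf B_d=(1+\Delta_d/3)^3$, the same bound holds for $|\mathsf B_{2^id}\lambda(0)-\lambda(0)|$. As $\sum_{i\le j}3^{-i}4^{i-j}\le4\cdot3^{-j}$, it follows that
\begin{equation}\label{e:jump}
 |\Delta_d\lambda(0)|+\E|\lambda_{\alpha'}(0)-\lambda(0)|\le C\sum_j3^{-j}\epsilon_j\le C\,\E\big(\mathcal E(\alpha)-\mathcal E(\alpha')\big).
\end{equation}
Averaging over $d$ proves the lemma for jumps.

For an opening, let $\alpha_1=\widetilde{\alpha^v}$, $\lambda_1=\lambda_{\alpha_1}$ and $\Delta=\Delta_v$. By \eqref{e:spline} and \eqref{e:ext},
\[
 \lambda_1(0)=(1+\Delta/8)\mathsf B_v\lambda(0),\qquad \Delta_{v/2}\lambda_1(0)=\tfrac14\Delta\mathsf B_v\lambda(0).
\]
Consequently
\[
 \lambda_1(0)-\lambda(0)-\tfrac92\Delta_{v/2}\lambda_1(0)=\big((1-\Delta)(1+\Delta/3)^3-1\big)\lambda(0).
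\]
The operator on the right is a linear combination of $\Delta^2$, $\Delta^3$ and $\Delta^4$. Also $\Delta^4\lambda(0)$ is a combination of the values of $\Delta^3\lambda$ at $0$ and $\pm v$. So \eqref{e:en2} bounds the right side by $C(\mathcal E(\alpha)-\mathcal E(\alpha_1))$. We then apply \eqref{e:jump} to $\alpha_1$ with $d=v/2$. It bounds both $|\Delta_{v/2}\lambda_1(0)|$ and $\E|\lambda_{\alpha'}(0)-\lambda_1(0)|$ by $C\,\E(\mathcal E(\alpha_1)-\mathcal E(\alpha'))$. Adding these bounds completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:var}]
Start with $\alpha_p=\delta_p$ on $L$, for which
\[
 \lambda_\alpha(s)=\int h(x)f(S^sx)g(T^sx)\,d\mu.
\]
Perform the operations of the chain with independent random choices. After $m$ moves, the expectation of $\lambda(0)$ is $\int hA_m\,d\mu$, where now $A_m=A(\kappa_m;f,g)$. Let $\mathcal E_m(h)\in[0,C]$ be the expected total energy at that time. Lemma \ref{l:move} gives, for every $|h|\le1$,
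\begin{equation}\label{e:step}
 \Big|\int h(A_m-A_{m-1})\,d\mu\Big|\le C\big(\mathcal E_{m-1}(h)-\mathcal E_m(h)\big).
\end{equation}

As in \cite{O1}, we estimate the cost of changing $h$. We claim that if $|h|,|h'|\le\gamma\le1$, then
\begin{equation}\label{e:switch}
 |\mathcal E_m(h)-\mathcal E_m(h')|\le C\gamma\|h-h'\|_1.
\end{equation}
Each energy involving $h$ has the form $\Psi(YY^*)$, where $W_0$ or $W_0^*$ is a block of columns of $Y$. Its gradient in $Y$ is $3(YY^*)^{1/2}Y$. By Cauchy--Schwarz, each entry of the gradient is at most three times the product of the norms of the corresponding row and column of $Y$. At the entry of $W_0$ indexed by $(y_0,y_1)$, this is at most $C\gamma(\beta_0(y_0)\beta_1(y_1))^{1/2}$, all along the segment from $h$ to $h'$. So the energy changes by at most
\[
 C\gamma\sum_{y_0,y_1}\beta_0(y_0)\beta_1(y_1)\,|h-h'|(S^{-y_0}T^{-y_1}x).
\]
Integration proves \eqref{e:switch}.

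Choose measurable $m_0(x)\le\dots\le m_J(x)$ attaining the maximum in the proposition, and denote the integral of that maximum by $\mathcal V$. Define
\[
 h_m(x)=\gamma\operatorname{sgn}\big(A_{m_j(x)}(x)-A_{m_{j-1}(x)}(x)\big)\qquad\text{if }m_{j-1}(x)<m\le m_j(x),
\]
and $h_m(x)=0$ if there is no such $j$. For each $x$, the sequence $h_m(x)$ changes value at most $J+1$ times. Thus $\sum_m\|h_{m+1}-h_m\|_1\le4J\gamma$. By \eqref{e:step} and \eqref{e:switch},
\begin{align*}
 \gamma\mathcal V&=\sum_{m=1}^N\int h_m(A_m-A_{m-1})\,d\mu\\
 &\le C\,\mathcal E_0(h_1)+C\sum_{m=1}^{N-1}|\mathcal E_m(h_{m+1})-\mathcal E_m(h_m)|\le C(1+J\gamma^2).
\end{align*}
The choice $\gamma=J^{-1/2}$ gives $\mathcal V\le C\sqrt J$.
\end{proof}

\section{Moving averages}

\begin{proof}[Proof of Theorem \ref{t:moving}]
Assume \eqref{e:cone}. Since $l_n\to\infty$, the intervals form a F\o lner sequence, and we can reorder them so that $l_n$ is nondecreasing. This does not affect convergence. For $k<n$,
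\[
 F_n-F_k\subset b_n-\{z:|z-b_k|\le l_n\}\subset b_n-\{z:|z-b_k|\le2l_n-l_k\}.
\]
By \eqref{e:cone} with $s=2l_n$, the union of these sets has at most $2Cl_n$ elements. So the sequence is tempered and Theorem \ref{t:main} applies.

If \eqref{e:cone} fails, then by \cite{BJR} every ergodic invertible transformation $S$ of a nonatomic standard probability space admits a set $E$ for which the averages $\E_{t\in F_n}\mathbf 1_E(S^tx)$ diverge almost everywhere. Take $T=S$, $f=\mathbf 1_E$ and $g=1$.
\end{proof}

\end{document}
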